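\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\wedge}
\DeclareMathOperator{\OB}{OB}

\begin{document}
\title[Tight manifolds with vanishing contact homology]{Left-handed Dehn twists and tight contact manifolds with vanishing contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension greater than $3$ there are closed tight contact manifolds whose contact homology vanishes. We start from the open book with page $T^*S^2$ whose monodromy is the square of a left-handed Dehn twist. One Legendrian surgery turns it into the overtwisted sphere of Bourgeois and van Koert. Nevertheless it has a weak filling, which we write down using a deformation of the page due to Seidel. In particular, Legendrian surgery does not preserve tightness in dimension $5$. Branched covers give similar examples in higher dimensions. A further surgery yields universally tight manifolds whose contact homology vanishes even with group ring coefficients, and connected sums give infinitely many tight examples in each dimension.
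\end{abstract}

\maketitle

\section{Introduction}
Following a suggestion of Giroux, Bourgeois and van Koert \cite{BvK} studied the contact sphere whose open book has page $T^*S^{n-1}$ and a left-handed Dehn twist as monodromy. They proved that its connected sum with any contact manifold has vanishing contact homology. Overtwistedness in higher dimensions was defined later by Borman, Eliashberg and Murphy \cite{BEM}, and Casals, Murphy and Presas \cite{CMP} showed that all left-handed stabilizations are overtwisted. By the classification in \cite{BEM}, every overtwisted manifold is in turn such a connected sum. The theorem of Bourgeois and van Koert therefore says exactly that overtwisted manifolds have vanishing contact homology.

This leaves the question whether contact homology can also vanish on a tight manifold. In dimension $3$ it can. The first examples are due to Avdek \cite{Av}, and more were found by Li and Zhou \cite{LZ} and by Avdek, Li and Zhou \cite{ALZ}. Their tightness is detected by Heegaard Floer homology.

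In higher dimensions there are several vanishing theorems whose proofs do not produce an overtwisted disk. Chiang, Ding and van Koert \cite{CDvK} treat certain left-handed fibered and fractional twists, and \cite{Zh,ALZ} treat large classes of contact $(+1)$-surgeries. As far as we know, no manifold of dimension at least $5$ with vanishing contact homology has been shown to be tight. The problem is recorded as a folklore question in \cite[Question~1.7]{Zh}, where Zhou points out the difficulty: the usual criteria for tightness in these dimensions all amount to the non-vanishing of contact homology.

We shall answer this question in all dimensions greater than $3$. The idea is to use two left-handed Dehn twists on $T^*S^2$ instead of one. Legendrian surgery on the zero section $L$ of a page cancels one of them, so contact homology with rational coefficients still vanishes. On the other hand, Seidel \cite[Proposition~1.1]{Se} observed that the square of a four-dimensional Dehn twist becomes symplectically trivial as soon as the symplectic form is deformed to have non-zero area on $L$. We turn this deformation into a weak filling. Since $L$ has non-zero area, the surgery handle cannot be attached to that filling.

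Murphy and Siegel \cite{MS} used the same observation of Seidel to construct non-flexible Weinstein domains that become flexible after a handle attachment. Our five-dimensional example can be seen as a contact counterpart of theirs. To raise the dimension we follow Gironella's construction of virtually overtwisted manifolds \cite{Gir}, which builds on \cite{Bo,NP,MNW}.

\subsection{Summary of results and some remarks}
Unless stated otherwise, contact manifolds are closed, connected, cooriented and of dimension $2n-1\geq 5$. Tight means not overtwisted in the sense of \cite{BEM}. We write $HC_*$ for the full contact homology algebra of \cite{EGH}, as constructed by Pardon \cite{Pa}.

The coefficients will matter. The papers \cite{Zh,ALZ} work over a field, whereas \cite{BvK} uses the group ring of $H_2(M)=H_2(M;\Z)$. Vanishing over the group ring is the stronger condition, since it implies vanishing over every algebra over that ring. We adopt the stronger convention.

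\begin{definition}
A contact manifold $M$ is \emph{algebraically overtwisted} if
$$HC_*(M;\Q[H_2(M)])=0.$$
\end{definition}

Our main theorem replaces the sphere of Bourgeois and van Koert by a summand which still kills contact homology, but leaves fillable manifolds tight.

\begin{theorem}\label{thm:main}
For every $n\geq 3$ there is a contact manifold $P$ of dimension $2n-1$, with finite fundamental group and weakly fillable universal cover, such that the following holds for every contact manifold $M$ of the same dimension.
\begin{enumerate}
\item The connected sum $M\# P$ is algebraically overtwisted and has no weak filling.
\item If $M$, or a finite cover of $M$, is weakly fillable, then $M\# P$ is tight.
\end{enumerate}
For $n=3$, the manifold $P$ is an integral homology sphere.
\end{theorem}

In particular, $P$ is universally tight and algebraically overtwisted. The sums $P\#\cdots\# P$ have different fundamental groups, so there are infinitely many tight, algebraically overtwisted manifolds in each dimension. With rational coefficients we obtain examples that are simply connected and even weakly fillable. Let $\tau$ denote the right-handed Dehn twist on $T^*S^2$.

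\begin{theorem}\label{thm:weak}
\begin{enumerate}
\item For every $k\geq 1$, the open book with page $T^*S^2$ and monodromy $\tau^{-2k}$ supports a weakly fillable contact structure on $S^2\times S^3$ whose contact homology over $\Q$ vanishes.
\item For every $n\geq 3$ there is a simply connected, weakly fillable contact manifold $Y$ of dimension $2n-1$ which becomes overtwisted after contact surgery along one isotropic $2$-sphere. It is tight and satisfies $HC_*(Y;\Q)=0$.
\end{enumerate}
\end{theorem}

So tightness is not preserved by Legendrian surgery in dimension $5$, nor by subcritical surgery in dimension $7$ and above. In dimension $3$ both kinds of surgery preserve tightness, by theorems of Wand \cite{Wa} and Colin \cite{Co}.

Unlike the construction in \cite{BvK}, ours changes the diffeomorphism type of $M$. We do not obtain tight examples on spheres; see Question~\ref{q:sphere}.

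\subsection{Plan of the paper}
Section~\ref{sec:prelims} lists the results that we quote, proves two lemmas on surgery and gives an explicit model for the open books. Their weak fillings are constructed in Section~\ref{sec:fillings}. In Section~\ref{sec:higher} we raise the dimension and finish the proof of Theorem~\ref{thm:weak}. The manifold $P$ is built in Section~\ref{sec:cover}. Section~\ref{sec:sums} deals with connected sums and contains the proof of Theorem~\ref{thm:main}.

\section{Preliminaries and setup}\label{sec:prelims}
We write $\lambda_0=\frac12\sum r_j^2\,d\varphi_j$ for the radial Liouville form on any $\C^m$, and $D(R)\subset\C$ for the open disk of radius $R$.

\subsection{Overtwistedness, fillings and contact homology}
Following Massot, Niederkr\"uger and Wendl \cite{MNW}, a compact symplectic manifold $(W,\omega)$ is a {\bf weak filling} of $(M,\ker\alpha)$ if $\partial W=M$, with the orientation given by $\alpha\w d\alpha^{n-1}$, and
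\begin{equation}\label{eq:weak}
\alpha\w(\omega_M+T\,d\alpha)^{n-1}>0\qquad\text{for all }T\geq 0.
\end{equation}
Here $\omega_M$ is the restriction of $\omega$ to $TM$. The condition is pointwise and does not depend on the contact form. It holds whenever $\omega_M$ is sufficiently $C^0$-close to $d\alpha$, because $(\omega_M+T\,d\alpha)/(1+T)$ is then close to $d\alpha$ uniformly in $T$. It is also preserved if $\omega$ is multiplied by a positive constant.

Holomorphic curves enter this paper only through the second and third of the following known results.

\begin{theorem}[{\cite[Theorem~1.1]{CMP}}]\label{thm:CMP}
Let $\alpha_{ot}$ be an overtwisted contact form on $\R^3$. A possibly open contact manifold of dimension $2n-1\geq5$ is overtwisted if and only if $(\R^3\times\C^{n-2},\ker(\alpha_{ot}+\lambda_0))$ admits a contact embedding into it. A left-handed stabilization of an open book supports an overtwisted contact structure.
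\end{theorem}

\begin{theorem}[{\cite{SSZ}}]\label{thm:tight}
Weakly fillable contact manifolds are tight.
\end{theorem}

For semipositive fillings, which include all fillings of $5$-manifolds, this already follows from \cite{Ni,MNW,BEM}.

\begin{theorem}\label{thm:HC}
\begin{enumerate}
\item {\rm(\cite{EGH,Pa})} An exact symplectic cobordism $X$ with positive end $M_+$ and negative end $M_-$ induces unital ring homomorphisms
\begin{align*}
HC_*(M_+;\Q)&\longrightarrow HC_*(M_-;\Q),\\
HC_*(M_+;\Q[H_2(M_+)])&\longrightarrow HC_*(M_-;\Q[H_2(X)]).
\end{align*}
\item {\rm(\cite{BvK}, with \cite{BEM,CMP})} Overtwisted contact manifolds are algebraically overtwisted.
\end{enumerate}
\end{theorem}

An overtwisted disk is compact. Hence Theorem~\ref{thm:CMP} shows that an overtwisted manifold contains a smoothly embedded closed ball with overtwisted interior. Such a ball lifts to every cover, so a contact manifold with a tight cover is tight.

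\subsection{Contact surgery}\label{sec:surgery}
An isotropic sphere is {\bf framed} if its conformal symplectic normal bundle is trivialized. For a disjoint union $K\subset M$ of framed isotropic spheres, we denote by $M(K)$ the result of contact surgery along $K$; see \cite{We} and \cite[Section~6.2]{Ge}. It is the positive end of an exact cobordism obtained by attaching handles to $[0,1]\times M$. Connected sums are surgeries along $0$-spheres.

We shall need the model for a $2$-sphere $L$. On $\R^3\times\R^3\times\C^{n-3}$, with coordinates $(x,y,u)$, take the Liouville form and vector field
$$
\Lambda=2x\cdot dy+y\cdot dx+\lambda_0,\qquad v=2x\,\partial_x-y\,\partial_y+\tfrac12 u\,\partial_u .
$$
Identify a neighborhood of $L$ in $M$ with a neighborhood $\mathcal N$ of $\{x=0,u=0\}$ in the hypersurface $\{|y|=1\}$. Then $M(L)$ is the union of $M\setminus L$ with the space of those flow lines of $v$ that meet $\mathcal N\setminus L$ or lie in $\{y=0\}\setminus\{0\}$. The latter flow lines form the {\bf belt sphere}. It has codimension $3$ in $M(L)$, and its complement is $M\setminus L$.

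To get a contact form on $M(L)$, take $\mathcal N=\{|y|=1,\ |x|^2+|u|^2<\delta\}$ and choose a contact form $\alpha$ on $M$ that equals $\Lambda$ on $\mathcal N$. Replace $\mathcal N$ by the upper boundary
$$\mathcal H\subset\{|y|\leq1,\ |x|^2+|u|^2<\delta\}$$
of Weinstein's handle. This hypersurface agrees with $\mathcal N$ where $|x|^2+|u|^2$ is close to $\delta$, and it meets each of the above flow lines once and transversely. The forms $\alpha$ and $\Lambda|_{\mathcal H}$ fit together to a contact form $\alpha_L$ on $M(L)$.

\begin{definition}
A framed isotropic $2$-sphere $L\subset M$ is \emph{overtwisting} if $M(L)$ is overtwisted.
\end{definition}

The first lemma gives us room for further surgeries.

\begin{lemma}\label{lem:room}
Let $L\subset M$ be overtwisting. There is a connected open set $U\subset M\setminus L$ with the following properties.
\begin{enumerate}
\item The map $\pi_1(U)\to\pi_1(M)$ is an isomorphism.
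\item The set $U$ contains a $2$-sphere that is homotopic to $L$ in $M$.
\item The sphere $L$ remains overtwisting after contact surgeries along spheres in $U$, and after a connected sum performed in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta\subset M(L)$ be a smoothly embedded closed ball with overtwisted interior, and let $S$ be the belt sphere. Contactomorphisms act transitively on $M(L)$, so we may assume that $\Delta$ misses some point of $S$. Put
$$U=M(L)\setminus(\Delta\cup S)\subset M\setminus L.$$
Removing a ball or a submanifold of codimension at least $3$ affects neither connectedness nor the fundamental group. Since $L$ also has codimension at least $3$, we get (1). A small meridian of $S$ at a point outside $\Delta$ lies in $U$, and in $M$ it is a parallel copy of $L$. This gives (2). Finally, the operations in (3) commute with the surgery along $L$ and do not touch $\Delta$.
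\end{proof}

The second lemma is standard, and we include the collar argument from \cite{MNW} for convenience. Here $M$ may be disconnected.

\begin{lemma}\label{lem:handle}
Let $(W,\omega)$ be a weak filling of $M$ and let $K\subset M$ be a disjoint union of framed isotropic spheres on which $\omega$ is exact. Then $M(K)$ has a weak filling whose symplectic form is cohomologous to $\omega$ on $M\setminus K$.
\end{lemma}
\begin{proof}
By \eqref{eq:weak}, the form $\omega_M+d(t\alpha)$ is symplectic on $[0,\infty)\times M$. We attach this collar to $W$ by the neighborhood theorem for hypersurfaces. Choose a $1$-form $\nu$ on $M$ with $d\nu=\omega_M$ near $K$, and a function $\kappa:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $T>0$, replace the form on the collar by
$$
\omega_M+d\big(t\alpha-\kappa(t/T)\nu\big)
=dt\w\Big(\alpha-\frac{\kappa'(t/T)}{T}\nu\Big)+t\Big(d\alpha+\frac{\omega_M-\kappa(t/T)d\nu}{t}\Big).
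$$
Nothing changes for $t\leq T$. If $T$ is large and $t\geq T$, the two brackets on the right are $C^0$-close to $\alpha$ and $d\alpha$. So the form is symplectic, and cutting at $t=3T$ gives a weak filling. Near $\{3T\}\times K$ the form equals $d(t\alpha)$, so we can attach Weinstein handles there. The new part of the boundary is of contact type and hence satisfies \eqref{eq:weak}. On the old part we have changed $\omega_M$ by an exact form.
\end{proof}

\subsection{An open book with left-handed Dehn twists}\label{sec:model}
We use the coordinates
$$
T^*S^2=\{(q,p)\in\R^3\times\R^3 \mid |q|=1,\ q\cdot p=0\},\qquad \lambda=p\cdot dq,\qquad \rho=|p|.
$$
Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$. Away from the zero section, $X_\rho$ generates the normalized geodesic flow $\sigma_t$. This flow is $2\pi$-periodic, it preserves $\lambda$, and $\lambda(X_\rho)=\rho$.

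Let $g$ be a function that equals $m\pi$ near $0$ and vanishes for large arguments. Then $x\mapsto\sigma_{g(\rho(x))}(x)$ extends over the zero section and represents the power $\tau^m$ of the right-handed Dehn twist. We write $\OB(\tau^m)$ for the contact manifold supported by the open book with page $T^*S^2$ and this monodromy. The monodromy is read off from the return map of the Reeb flow, so $\OB(\tau)$ is the standard sphere. The sphere $\OB(\tau^{-1})$ is the left-handed stabilization studied in \cite{BvK}, and it is overtwisted by Theorem~\ref{thm:CMP}.

The following model for $\OB(\tau^{-2k})$, $k\geq 1$, is adapted from the one in \cite{BvK}. Choose a smooth concave function $h$ on $[0,\infty)$ such that
$$
h(\rho)=1+k\rho\ \text{ on }[0,3],\qquad h\text{ is constant on }[4,5],\qquad h(6)=0.
$$
Concavity gives $h>0$ on $[0,6)$, $h'(6)<0$ and $h-\rho h'\geq1$. Define
\begin{align*}
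A&=\{x\in T^*S^2\mid\rho<3\}\times\R/2\pi\Z,\\
B&=\{(x,z)\in T^*S^2\times\C\mid 0<\rho\leq 6,\ \tfrac12|z|^2=h(\rho)\}.
\end{align*}
On $A$ we take the contact form $\lambda+d\varphi$. On $B$ we take the restriction of $\lambda+\lambda_0$. This is a contact form, because the derivative of $\frac12|z|^2-h(\rho)$ along the Liouville field equals $h-\rho h'>0$ on $B$. We glue the parts of $A$ and $B$ where $0<\rho<3$ by
\begin{equation}\label{eq:glue}
\Psi(x,\varphi)=\big(\sigma_{-k\varphi}(x),\sqrt{2h(\rho)}\,e^{i\varphi}\big).
\end{equation}
Since
$$\Psi^*(\lambda+\lambda_0)=\lambda-k\rho\,d\varphi+(1+k\rho)\,d\varphi=\lambda+d\varphi,$$
we get a closed manifold $Y_k=A\cup_\Psi B$ with a contact form $\alpha$.

The angle $\varphi=\arg z$ defines an open book on $Y_k$ with binding $\{z=0\}$ and page $(\{\rho\leq 6\},\lambda)$. The Reeb field is $\partial_\varphi$ on $A$, and on $B$ it is a positive multiple of $\partial_\varphi-h'(\rho)X_\rho$. So the open book supports $\ker\alpha$, and the return map is $\sigma_{-2\pi h'(\rho)}$. On $\{\rho\leq5\}$ this map is $\tau^{-2k}$, while $\{\rho\geq 4\}$ is a standard neighborhood of the binding. Thus $Y_k=\OB(\tau^{-2k})$.

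Let $L=\{p=0,\varphi=0\}\subset A$ be the zero section of a page. It is Legendrian. Surgery along a Legendrian sphere in a page composes the monodromy with the right-handed Dehn twist along that sphere; see \cite{vK}. We conclude the following.

\begin{lemma}\label{lem:surgery}
The overtwisted sphere $\OB(\tau^{-1})$ is obtained from $Y_k$ by $2k-1$ Legendrian surgeries. The sphere $L\subset Y_1$ is overtwisting. \qed
\end{lemma}

\section{Weak fillings}\label{sec:fillings}
The closure of $B$ bounds a domain in $T^*S^2\times\C$, but it is singular over the zero section, and the map \eqref{eq:glue} does not extend there. Both defects disappear after deforming the symplectic form.

\subsection{Deforming the geodesic flow}
We first recall Seidel's circle action \cite{Se}. Let $\eta$ be the pull-back to $T^*S^2$ of the area form $\eta_q(e,e')=q\cdot(e\times e')$. For $s\in\R$ put
$$\omega_s=d\lambda+s\eta.$$
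These forms are symplectic, since $\omega_s^2=d\lambda^2$. For $a\in\R^3$, the infinitesimal rotation $v_a=(a\times q,a\times p)$ satisfies $\iota_{v_a}d\lambda=-d\big(a\cdot(q\times p)\big)$ and $\iota_{v_a}\eta=d(a\cdot q)$. Hence the $SO(3)$-action on $(T^*S^2,\omega_s)$ has the equivariant moment map
$$
\mu_s=q\times p-sq,\qquad\text{with norm}\qquad \rho_s:=|\mu_s|=\sqrt{\rho^2+s^2}.
$$
At a point $x$ with $\mu_s(x)\neq0$, the Hamiltonian vector field of $\rho_s$ with respect to $\omega_s$ equals $v_a(x)$ for $a=\mu_s(x)/|\mu_s(x)|$. Its flow $\sigma^s_t$ therefore rotates $x$ by the angle $t$ about the axis $\mu_s(x)$.

It follows that $\sigma_t^s$ is $2\pi$-periodic, that it preserves $\rho$, and that $\sigma^0_t=\sigma_t$. Moreover, $\sigma^s_t(x)$ is smooth in $(s,t,x)$ wherever $(s,p)\neq(0,0)$. In particular, for $s\neq0$ we have a circle action on all of $T^*S^2$.

\subsection{The filling}
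\begin{proposition}\label{prop:filling}
For every real number $a\neq0$ there is a weak filling $(W,\omega)$ of $Y_k$ with $\int_L\omega=a$. The manifold $Y_k$ is diffeomorphic to $S^2\times S^3$, and $L$ generates $H_2(Y_k)$.
\end{proposition}
\begin{proof}
Choose a smooth function $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $s\neq 0$ define
$$
h_s(\rho)=\begin{cases}1+k\sqrt{\rho^2+s^2\chi(\rho)^2}&\text{for }\rho\leq3,\\ h(\rho)&\text{for }\rho\geq2.\end{cases}
$$
Then $h_s(\rho)$ is a smooth function on $T^*S^2$, and
$$
W_s=\{(x,z)\in T^*S^2\times\C\mid \tfrac12|z|^2\leq h_s(\rho)\}
$$
is a compact domain with smooth boundary. We give it the symplectic form $\Omega_s=\omega_s+d\lambda_0$.

Define $F_s:Y_k\to\partial W_s$ to be the inclusion on $B\cap\{\rho>2\}$, and put
$$
F_s(x,\varphi)=\big(\sigma^{s\chi(\rho)}_{-k\varphi}(x),\sqrt{2h_s(\rho)}\,e^{i\varphi}\big)\qquad\text{on }A.
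$$
For $2<\rho<3$ this is the gluing map \eqref{eq:glue}, so $F_s$ is well defined. It preserves $\rho$ and $\varphi$, and it is inverted by running the flow in the opposite direction. Hence $F_s$ is a diffeomorphism. It preserves orientations, because $\Omega_s^3=\Omega_0^3$ and the Liouville field of $\lambda+\lambda_0$ points out of $W_s$ where $\rho>2$.

We claim that $F_s^*\Omega_s\to d\alpha$ uniformly as $s\to0$. On the compact set $\{\rho\geq1\}$ this holds because $F_s$ depends smoothly on $s$ there, including at $s=0$, where it is the inclusion of $B$. On $\{\rho\leq1\}$ we have $h_s=1+k\rho_s$, and $\sigma^s_t$ is the Hamiltonian flow of $\rho_s$. Therefore
\begin{equation}\label{eq:pullback}
F_s^*\Omega_s=(\omega_s-k\,d\rho_s\w d\varphi)+d(1+k\rho_s)\w d\varphi=d\alpha+s\eta
\end{equation}
on this set, which proves the claim.

So $(W_s,\Omega_s)$ is a weak filling of $Y_k$ for all small $s\neq0$, of either sign. By \eqref{eq:pullback}, the area of $L$ is $4\pi s$. Rescaling $\Omega_s$ by a positive constant, we obtain any non-zero value.

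For the last statement, note that $h_s-\rho h_s'>0$ for small $s$. Indeed, this function equals $1+ks^2/\rho_s$ for $\rho\leq 1$, and it is close to $h-\rho h'$ for $\rho\geq1$. So the Liouville field of $\lambda+\lambda_0$ is transverse to $\partial W_s$. Its flow identifies $\partial W_s$ with the sphere bundle of the trivial bundle $T^*S^2\oplus\R^2$, and $F_s(L)$ is a section.
\end{proof}

Lemma~\ref{lem:surgery} and Theorem~\ref{thm:HC} give a unital homomorphism from the zero ring to $HC_*(Y_k;\Q)$. Hence $HC_*(Y_k;\Q)=0$, and the first part of Theorem~\ref{thm:weak} is proved.

We isolate the properties of $(Y_1,L)$ that are needed later, borrowing a word from \cite{Se}.

\begin{definition}
A \emph{fragile pair} $(Y,L)$ consists of a simply connected contact manifold $Y$ and an overtwisting sphere $L\subset Y$ such that for every $a\neq0$ there is a weak filling $(W,\omega)$ of $Y$ with $\int_L\omega=a$.
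\end{definition}

\begin{remark}\label{rem:zero}
An overtwisting sphere never has area zero in a weak filling. Otherwise Lemma~\ref{lem:handle} would give a weak filling of an overtwisted manifold.
\end{remark}

\section{Higher dimensions}\label{sec:higher}
We now construct fragile pairs by induction on the dimension.

\subsection{Surgery inside a large neighborhood}
Let $L\subset Y$ be overtwisting, and choose contact forms $\alpha$ on $Y$ and $\alpha_L$ on $Y(L)$ as in Section~\ref{sec:surgery}.

\begin{lemma}\label{lem:large}
There is $R>0$ with the following property. If $(Y\times D(R),\ker(\alpha+\lambda_0))$ is an open subset of a contact manifold $Y'$, then $L'=L\times\{0\}$, with the product framing, is overtwisting in $Y'$.
\end{lemma}
\begin{proof}
We first recall from \cite{CMP} why $(Y(L)\times D(R),\ker(\alpha_L+\lambda_0))$ is overtwisted for large $R$. Theorem~\ref{thm:CMP} gives an embedding $e:\R^3\times\C^{n-2}\to Y(L)$ with $e^*\alpha_L=f(\alpha_{ot}+\lambda_0)$ for a positive function $f$. Then $(m,z)\mapsto(e(m),\sqrt{f(m)}\,z)$ is a contact embedding of $\R^3\times\C^{n-1}$ into $Y(L)\times\C$. So the latter contains an overtwisted disk, which lies in $Y(L)\times D(R)$ for some $R$.

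It remains to embed $Y(L)\times D(R)$ into $Y'(L')$. The surgery model for $L'$ is the product of the model for $L$ with $(\C,\lambda_0)$. Its Liouville field is $v'=v+\frac12z\,\partial_z$, and we use $\mathcal N\times D(R)$ as the neighborhood of $L'$.

Flow lines of $v'$ project to flow lines of $v$, so they meet $\mathcal H\times D(R)$ transversely and at most once. The points of $\mathcal H\times D(R)$ with $y=0$ give points of the belt sphere of $Y'(L')$. Every other point flows backwards to $(\mathcal N\setminus L)\times D(R)$, because $|y|\leq 1$ on $\mathcal H$ and $|z|$ decreases in backward time.

Sending a point to its flow line thus defines a contact embedding of $\mathcal H\times D(R)$ into $Y'(L')$. Its image is disjoint from $(Y\setminus\mathcal N)\times D(R)$, and it agrees with the inclusion where $\mathcal H$ agrees with $\mathcal N$. Together with the inclusion of $(Y\setminus\mathcal N)\times D(R)$, it gives the required embedding.
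\end{proof}

\subsection{Branched covers}
Bourgeois \cite{Bo} proved that for every closed contact manifold $(Y,\xi)$ there is a contact form $\beta$ on $Y\times T^2$ whose restriction to each fiber $Y\times\{x\}$ is a fixed contact form $\beta_Y$ for $\xi$. The next lemma is essentially contained in \cite[Section~5]{Gir}. The use of branched covers to enlarge neighborhoods goes back to \cite{NP}, and the filling argument to \cite{MNW}. We give a proof, since we need one contact structure that works for all fillings of $Y$.

\begin{lemma}\label{lem:branched}
Let $(Y,\ker\alpha)$ be simply connected and let $R>0$. There are a closed oriented surface $\Sigma$ of positive genus and a contact structure on $Y\times\Sigma$ with the following properties.
\begin{enumerate}
\item There is a contact embedding of $(Y\times D(R),\ker(\alpha+\lambda_0))$ into $Y\times\Sigma$ whose restriction to $Y\times\{0\}$ is homotopic to the inclusion of a fiber.
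\item If $(W,\omega)$ is a weak filling of $Y$ and $\omega_\Sigma$ is an area form, then $(W\times\Sigma,\omega+C\omega_\Sigma)$ is a weak filling of $Y\times\Sigma$ for large $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\dim Y=2n-1$, and orient $T^2$ so that $\beta\w d\beta^n>0$. Fix distinct points $x_0,x_1\in T^2$. The fiber over $x_0$ is a contact submanifold with trivial normal bundle. By the neighborhood theorem \cite[Section~2.5]{Ge}, it has a neighborhood $(Y\times D(\varepsilon),\ker(\alpha+\lambda_0))$ that misses the fiber over $x_1$. Take an integer $d>\max(1,8R^2/\varepsilon^2)$ and a cyclic cover $\Sigma\to T^2$ of degree $d$, totally branched over $x_0$ and $x_1$ and unbranched elsewhere. Let $\Pi:Y\times\Sigma\to Y\times T^2$ be the induced map.

Since $Y$ is simply connected, the fundamental group of $Y\times(D(\varepsilon)\setminus\{0\})$ is generated by a meridian of the fiber. The preimage of this set under $\Pi$ is therefore
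$$
Y\times(0,\varepsilon^2/2)\times\R/2\pi d\Z,\qquad\text{with contact form }\alpha+I\,d\varphi,
$$
where $I=\frac12r^2$. The rectangle $[\varepsilon^2/8,\varepsilon^2/4]\times[0,\pi d]$ has area greater than $\pi R^2$, so there is a symplectic embedding $j$ of $D(R)$ into it. Write $j^*(I\,d\varphi)=\lambda_0+df$, and let $\phi_t$ be the Reeb flow of $\alpha$. The embedding
\begin{equation}\label{eq:embedding}
(m,z)\longmapsto\big(\phi_{-f(z)}(m),j(z)\big)
\end{equation}
pulls $\alpha+I\,d\varphi$ back to $\alpha+\lambda_0$. Its image lies in a compact set disjoint from the two branch fibers. Its restriction to $Y\times\{0\}$ projects to a map $Y\to Y$ homotopic to the identity, and to a map $Y\to\Sigma$ that is null-homotopic because $\Sigma$ is aspherical.

Next we correct $\Pi^*\beta$ near the branch fibers. Choose a $1$-form $\nu$ on $\Sigma$ that equals $r^2d\varphi$ in oriented polar coordinates near each branch point. Take its support so small that $Y\times\operatorname{supp}\nu$ misses the image of \eqref{eq:embedding}. For $\beta'=\Pi^*\beta+\delta\nu$ we have
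$$
\beta'\w(d\beta')^n=\Pi^*(\beta\w d\beta^n)+\delta\big(\nu\w\Pi^*d\beta^n+n\,\beta_Y\w d\beta_Y^{n-1}\w d\nu\big).
$$
The first term is non-negative and vanishes only on the branch fibers, where the bracket is positive. By compactness, $\beta'$ is a contact form for small $\delta>0$. Fix such a $\delta$. Then (1) holds.

For (2) we compute on $Y\times\Sigma$ that
\begin{multline*}
\beta'\w(\omega_Y+C\omega_\Sigma+T\,d\beta')^n\\
=\beta'\w(\omega_Y+T\,d\beta')^n+nC\,\beta_Y\w(\omega_Y+T\,d\beta_Y)^{n-1}\w\omega_\Sigma .
\end{multline*}
The second term is positive for all $T\geq0$ by \eqref{eq:weak}. Since $\beta'$ is contact, the first term is positive for $T\geq T_0$, where $T_0$ does not depend on $C$. On the compact range $0\leq T\leq T_0$ the sum is positive once $C$ is large.
\end{proof}

\begin{proposition}\label{prop:fragile}
Fragile pairs exist in every dimension $2n-1\geq5$.
\end{proposition}
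\begin{proof}
The pair $(Y_1,L)$ is fragile by Lemma~\ref{lem:surgery} and Proposition~\ref{prop:filling}. Now let $(Y,L)$ be any fragile pair. Apply Lemma~\ref{lem:branched} with the form $\alpha$ and the radius $R$ from Lemma~\ref{lem:large}. We obtain an overtwisting sphere $L'\subset Y\times\Sigma$ that is homotopic to $L\times\{pt\}$. The weak fillings $W\times\Sigma$ realize every non-zero area on $L'$.

Take the set $U$ from Lemma~\ref{lem:room} for $L'$, and represent generators of $\pi_1(Y\times\Sigma)$ by disjoint framed isotropic circles in $U$. Surgery along these circles gives a simply connected contact manifold $Y'$ in which $L'$ is still overtwisting. By Lemma~\ref{lem:handle}, each weak filling of $Y\times\Sigma$ yields one of $Y'$ with the same area on $L'$. So $(Y',L')$ is a fragile pair, and $\dim Y'=\dim Y+2$.
\end{proof}

If $(Y,L)$ is fragile, then $Y$ is tight by Theorem~\ref{thm:tight} and $HC_*(Y;\Q)=0$ by Theorem~\ref{thm:HC}. This completes the proof of Theorem~\ref{thm:weak}.

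\section{Passing to a finite cover}\label{sec:cover}
The above argument does not give vanishing over $\Q[H_2(Y)]$, because the class of $L$ dies in the surgery cobordism. We would like $L$ to be null-homologous from the start. By Remark~\ref{rem:zero} this rules out weak fillings. However, the lifts of a null-homologous sphere to a finite cover can be homologically essential, and a weak filling of the cover suffices for tightness. We shall arrange this by means of the polynomial $1-t+t^2$, which equals $1$ at $t=1$ and vanishes at the primitive sixth roots of unity.

\subsection{The manifold $P$}
Consider the binary icosahedral group
$$G=\langle g,b\mid g^3=b^5=(gb)^2\rangle.$$
It is perfect of order $120$, and the element $g$ has order $6$. Attach two Weinstein $1$-handles and two Weinstein $2$-handles to the ball $D^{2n}$ according to this presentation. The resulting domain is acyclic, since $G$ is perfect and there are as many relations as generators. As $n\geq3$, its boundary $Z$ is a homology sphere with fundamental group $G$. The universal cover $\tilde Z$ is filled by the universal cover of the domain.

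\begin{construction}\label{con:P}
Let $(Y,L)$ be a fragile pair of dimension $2n-1$, with $Y=Y_1$ if $n=3$. Form $N=Y\# Z$ in such a way that $L$ remains overtwisting, using Lemma~\ref{lem:room}. Apply that lemma again to get an open set $U\subset N\setminus L$ with $\pi_1(U)=\pi_1(N)=G$ and a class $\ell\in\pi_2(U)$ represented by a sphere homotopic to $L$. Choose a map $f:S^2\to U$ in the class
\begin{equation}\label{eq:class}
(1-g+g^2)\cdot\ell\in\pi_2(U).
\end{equation}
In $H_2(N)$ this class equals $[L]$.

The contact structure $\xi$ of $N$ is trivial along the framed isotropic sphere $L$. So $f^*\xi$ has vanishing first Chern class, and it is isomorphic to $(TS^2\otimes\C)\oplus\C^{n-3}$. Gromov's $h$-principle \cite{EM} says that a map covered by a bundle monomorphism onto isotropic subspaces of $\xi$ is homotopic to an isotropic immersion. We apply it to $f$ inside $U$. Since $\dim U\geq5$, a generic isotropic perturbation of the immersion is an embedded sphere $K\subset U$. Its conformal symplectic normal bundle has vanishing first Chern class and is therefore trivial. Choose a framing and define
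$$P=N(K).$$
\end{construction}

\begin{lemma}\label{lem:topology}
The manifold $P$ has fundamental group $G$. The sphere $L\subset P$ is overtwisting and null-homologous. If $n=3$, then $P$ is an integral homology sphere.
\end{lemma}
\begin{proof}
Both $K$ and its belt sphere have codimension at least $3$, so $\pi_1(P)=\pi_1(N\setminus K)=G$. The sphere $L$ is overtwisting by Lemma~\ref{lem:room}. Now consider the exact sequence
$$
H_3(N)\longrightarrow H_3(N,N\setminus K)\longrightarrow H_2(N\setminus K)\longrightarrow H_2(N)\longrightarrow 0.
$$
For $n>3$ the second group is zero. For $n=3$ it is $\Z$, and the first map is the intersection number with $K$. In that case $[K]=[L]$ generates $H_2(N)\cong\Z$, so the first map is onto by Poincar\'e duality. In both cases $H_2(N\setminus K)\cong H_2(N)$. Hence $L$ is homologous in $N\setminus K$ to a parallel copy of $K$, which bounds a ball in $P$.

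The map $H_2(N\setminus K)\to H_2(P)$ is onto, since the belt sphere has codimension $3$. For $n=3$ we get $H_2(P)=0$. Also $H_1(P)=0$, and Poincar\'e duality gives the last claim.
\end{proof}

\subsection{Filling the universal cover}
\begin{proposition}\label{prop:cover}
The universal cover $\tilde P$ is weakly fillable.
\end{proposition}
\begin{proof}
The universal cover $\tilde N$ is the connected sum of $\tilde Z$ with $120$ copies $(Y_\gamma,L_\gamma)$ of $(Y,L)$, one for each $\gamma\in G$. We label them so that the isomorphism $\pi_2(N)\cong H_2(\tilde N)$ sends $\gamma\cdot\ell$ to $[L_\gamma]$. By \eqref{eq:class}, the lifts $K_\gamma$ of $K$ represent the classes
\begin{equation}\label{eq:lifts}
[K_\gamma]=[L_\gamma]-[L_{\gamma g}]+[L_{\gamma g^2}].
\end{equation}
Surgery on $\tilde N$ along all of these lifts gives $\tilde P$.

Define a function $a:G\to\R\setminus\{0\}$ as follows. For each left coset of $\langle g\rangle$ pick a representative $\gamma_0$, and assign to $\gamma_0,\gamma_0g,\ldots,\gamma_0g^5$ the values
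$$1,\quad 2,\quad 1,\quad -1,\quad -2,\quad -1.$$
Read cyclically, each of these numbers is the sum of its two neighbors. In other words,
\begin{equation}\label{eq:weights}
a(\gamma)-a(\gamma g)+a(\gamma g^2)=0\qquad\text{for all }\gamma\in G.
\end{equation}

Since $(Y,L)$ is fragile, we can give $Y_\gamma$ a weak filling in which $L_\gamma$ has area $a(\gamma)$. Join these fillings to the filling of $\tilde Z$ by $1$-handles, using Lemma~\ref{lem:handle}. This gives a weak filling of $\tilde N$ in which each $L_\gamma$ still has area $a(\gamma)$. By \eqref{eq:lifts} and \eqref{eq:weights}, every $K_\gamma$ has area zero. A second application of Lemma~\ref{lem:handle} gives a weak filling of $\tilde P$.
\end{proof}

\section{Connected sums}\label{sec:sums}
We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $P$ from Construction~\ref{con:P}. The statements about its topology and its universal cover are Lemma~\ref{lem:topology} and Proposition~\ref{prop:cover}.

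The contact connected sum does not depend on the choice of Darboux balls. So by Lemmas~\ref{lem:room} and~\ref{lem:topology}, the manifold $M'=M\# P$ contains an overtwisting sphere $L$ that is null-homologous. Remark~\ref{rem:zero} shows that $M'$ has no weak filling. The surgery cobordism $X$ from $M'$ to $M'(L)$ is homotopy equivalent to $M'$ with a $3$-cell attached along $L$. Hence the inclusion induces an isomorphism $H_2(M')\cong H_2(X)$. Theorem~\ref{thm:HC} now gives a unital homomorphism
$$
0=HC_*\big(M'(L);\Q[H_2(M'(L))]\big)\longrightarrow HC_*\big(M';\Q[H_2(M')]\big).
$$
So $1=0$ in the target, which proves (1).

For (2), let $\hat M$ be a weakly fillable cover of $M$ of finite degree $m$. Take $120$ copies of $\hat M$ and $m$ copies of $\tilde P$. Each of the two Darboux balls used to form $M\# P$ then has $120m$ lifts. Pair off these lifts and perform surgery along the corresponding $0$-spheres. Every component of the result is a finite cover of $M\# P$, and it is weakly fillable by Proposition~\ref{prop:cover} and Lemma~\ref{lem:handle}. This cover is tight by Theorem~\ref{thm:tight}, and hence so is $M\# P$.
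\end{proof}

Our proof of tightness needs non-zero second real cohomology in some cover, so it does not apply to spheres. The odd powers of a left-handed Dehn twist give a natural test case. The open books $\OB(\tau^{-2k-1})$ are contact structures on $S^5$, and their contact homology vanishes by the same surgery argument as for $Y_k$.

\begin{question}\label{q:sphere}
Does $S^{2n-1}$ carry a tight, algebraically overtwisted contact structure for some $n\geq3$? Is $\OB(\tau^{-3})$ an example?
\end{question}

\begin{thebibliography}{99}
\bibitem{Av} R.~Avdek, \emph{Combinatorial Reeb dynamics on punctured contact $3$-manifolds}, Geom. Topol. \textbf{27} (2023), 953--1082.
\bibitem{ALZ} R.~Avdek, Y.~Li and Z.~Zhou, \emph{Algebraic overtwistedness of contact $(+1)$-surgeries via augmented Floer theories}, arXiv:2610.19333.
\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.
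\bibitem{Bo} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002), no.~30, 1571--1574.
\bibitem{BvK} F.~Bourgeois and O.~van Koert, \emph{Contact homology of left-handed stabilizations and plumbing of open books}, Commun. Contemp. Math. \textbf{12} (2010), 223--263.
\bibitem{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. \textbf{32} (2019), 563--604.
\bibitem{CDvK} R.~Chiang, F.~Ding and O.~van Koert, \emph{Non-fillable invariant contact structures on principal circle bundles and left-handed twists}, arXiv:1312.3526.
\bibitem{Co} V.~Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 659--663.
\bibitem{EGH} Y.~Eliashberg, A.~Givental and H.~Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal. (2000), Special Volume, Part II, 560--673.
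\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math., vol.~48, Amer. Math. Soc., 2002.
\bibitem{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.
\bibitem{Gir} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. \textbf{376} (2020), 957--1008.
\bibitem{vK} O.~van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. \textbf{10} (2017), 425--455.
\bibitem{LZ} Y.~Li and Z.~Zhou, \emph{Algebraically overtwisted tight $3$-manifolds from $+1$ surgeries}, arXiv:2403.19982.
\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013), 287--373.
\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. \textbf{22} (2018), 2367--2401.
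\bibitem{Ni} K.~Niederkr\"uger, \emph{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. \textbf{6} (2006), 2473--2508.
\bibitem{NP} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. \textbf{14} (2010), 719--754.
\bibitem{Pa} J.~Pardon, \emph{Contact homology and virtual fundamental cycles}, J. Amer. Math. Soc. \textbf{32} (2019), 825--919.
\bibitem{SSZ} W.~Schmaltz, S.~Suhr and K.~Zehmisch, \emph{Non-fillability of overtwisted contact manifolds via polyfolds}, Arnold Math. J. \textbf{11} (2025), no.~2.
\bibitem{Se} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Symplectic $4$-manifolds and algebraic surfaces, Lecture Notes in Math., vol.~1938, Springer, 2008, 231--267.
\bibitem{Wa} A.~Wand, \emph{Tightness is preserved by Legendrian surgery}, Ann. of Math. (2) \textbf{182} (2015), 723--738.
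\bibitem{We} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.
\bibitem{Zh} Z.~Zhou, \emph{Contact $(+1)$-surgeries and algebraic overtwistedness}, arXiv:2307.12635.
\end{thebibliography}

\end{document}
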